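\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algpseudocode,hyperref}
\algtext*{EndIf}\algtext*{EndFor}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\bw}{\bar\omega}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\OO}{\mathsf{O}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\WW}{\mathsf{W}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}

\title{All Pairs Non-decreasing Paths and Bottleneck Paths\\ below the Duan--Pettie Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm for the All Pairs Non-decreasing Paths (APNP) problem on real-weighted simple digraphs with expected running time $O(n^{21/8-\varepsilon})$, for an absolute constant $\varepsilon>0$. The same bound follows for All Pairs Bottleneck Paths and the $(\max,\min)$-matrix product. The previous bound for all three problems was $\tilde O(n^{(3+\omega)/2})$ [Duan, Pettie 2009; Duan, Jin, Wu 2019], which is $n^{21/8+o(1)}$ with $\omega\le 9/4$ [OpenAI 2026]. The gain does not come from a better bound on $\omega$: we beat the exponent $(3+\bw)/2$ for every upper bound $\bw>11/5$ on $\omega$. We do not compute $\varepsilon$.
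\end{abstract}

\section{Introduction}

A path in an edge-weighted digraph is \emph{non-decreasing} if no edge on it is lighter than the edge before it. Its weight is the weight of its last edge. When the vertices are stations and the weights are the times in a timetable, the lightest non-decreasing path between two stations is the itinerary that arrives first. The single source problem goes back to Minty~\cite{Min58} and takes linear time on a word RAM~\cite{Vas10}.

The \emph{All Pairs Non-decreasing Paths} (APNP) problem asks for this minimum weight for every ordered pair of vertices. Vassilevska Williams~\cite{Vas10} solved it in truly subcubic time, and Duan, Gu and Zhang~\cite{DGZ18} lowered the exponent. Duan, Jin and Wu~\cite{DJW19} then reached $\tilde O(n^{(3+\omega)/2})$, where $\omega$ is the exponent of matrix multiplication.

That bound cannot be improved without also improving the \emph{$(\max,\min)$-product}, $C_{ij}=\max_k\min(A_{ik},B_{kj})$, and \emph{All Pairs Bottleneck Paths} (APBP), which asks for the path between each pair whose lightest edge is heaviest. These problems were solved in truly subcubic time in~\cite{VWY09}, and in $\tilde O(n^{(3+\omega)/2})$ time by Duan and Pettie~\cite{DP09} in 2009. To our knowledge, their exponent has since moved only when $\omega$ has. With the recent bound $\omega\le9/4$~\cite{OAI26} it is $21/8$. New bounds on rectangular multiplication~\cite{Uzn26} do better for the related dominance product, but the most expensive products in~\cite{DP09,DJW19} are square.

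Alman and Vassilevska Williams~\cite{AV26} recently refuted the APSP and 3SUM hypotheses. They compute selected entries of an $N\times D\times N$ product in truly subquadratic time for $D\le N^{0.12}$, and Majdoddin~\cite{Maj26} extends the range to $D\le N^{0.172}$. This removed the hypothesis behind Fischer's $n^{2.5-o(1)}$ lower bound for our three problems~\cite{Fis26}, but it did not give a faster algorithm for any of them.

\subsection{Our results}

We work on a word RAM with $O(\log n)$-bit words. Edge weights are only compared.

\begin{theorem}\label{thm:main}
Suppose $\omega\le\bw$ and $11/5<\bw\le9/4$. There is $\varepsilon>0$ such that APNP on directed simple graphs has a Las Vegas algorithm with expected time $O(n^{(3+\bw)/2-\varepsilon})$. In particular, APNP can be solved in expected time $O(n^{21/8-\varepsilon})$.
\end{theorem}

\begin{corollary}\label{cor:main}
The $(\min,\le)$-product, the $(\max,\min)$-product and APBP can be computed within the same bound.
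\end{corollary}

So the exponent $(3+\omega)/2$ is not optimal for these problems unless $\omega\le11/5$. The result has two limits. We prove that $\varepsilon$ exists, and any value extracted from the proof would be very small. We also obtain no improvement over $(3+\omega)/2$ if $\omega\le 11/5$.

The algorithm starts from the recursive partition of the edges in~\cite{DJW19}. Only a narrow range of recursion levels is expensive. On those levels we replace each matrix product by an outdated product, shared by many recursive calls, plus a sparse correction. The correction is never written down. Its entries are computed on demand, which matters because APNP reveals the entries it needs only as the search proceeds. This adaptivity is absent from the matrix products in Corollary~\ref{cor:main}, which are known to reduce to an offline triangle problem~\cite{VX20}.

To compute entries of the correction, we merge rows and columns at random, as in the triangle listing algorithm of~\cite{BPVZ14}. This leaves thin products with $D$ slightly above $N^{6/13}$ when $\bw=9/4$, which is far outside the range of~\cite{AV26,Maj26}. We therefore prove the following tool.

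\begin{theorem}\label{thm:thin}
For all $\beta<1/2$ and $\xi>0$ there is $\delta>0$ with the following property. An $N\times D$ and a $D\times N$ integer matrix, with $D\le N^\beta$ and entries of absolute value $N^{O(1)}$, can be preprocessed deterministically in $O(N^{2-\delta})$ time so that any entry of their product can be computed in $O(N^\xi)$ time.
\end{theorem}

The form of this statement, and the idea of storing shared products while evaluating private ones at query time, come from~\cite{AV26}. The proof combines the degenerations of~\cite{OAI26}, used for rectangular products in~\cite{Uzn26}, with the non-rigidity of Kronecker powers~\cite{Alm21,Kiv21}.

\subsection{Organization of this paper}

Section~\ref{sec:prelim} fixes notation and partitions the edges. Section~\ref{sec:tech} develops the subroutines, assuming Theorem~\ref{thm:thin}. Section~\ref{sec:main} assembles them and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Section~\ref{sec:thin} proves Theorem~\ref{thm:thin} and can be read on its own. Appendix~\ref{app} proves two known facts in the form we need.

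\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions}

\paragraph*{APNP problem}
For $i\ne k$, let $OPT(i,k)$ be the least weight of a non-decreasing path from $i$ to $k$. By~\cite[Appendix A]{DJW19}, APNP on a simple digraph reduces in $\tilde O(n^2)$ time to APNP on a multigraph with the same vertices, at most twice as many edges, and distinct weights. We work with such a multigraph. We replace each weight by its rank $0,1,2,\dots$, which we call the \emph{time} of the edge.

The pair $(i,k)$ is \emph{reached} at time $OPT(i,k)$, and we call $i$ its \emph{source}. The pairs $(i,i)$ are reached before time $0$. For an interval $I$ of times, $n_I$ is the number of pairs reached during $I$. We identify a set of pairs with its $0/1$ matrix.

\paragraph*{Parameters}
Fix $\bw$ as in Theorem~\ref{thm:main}, and let $\Delta=n^{(\bw-1)/2}$. Then
\[
n^{3/5}<\Delta\le n^{5/8},\qquad n\Delta^2=n^{\bw},\qquad n^2\Delta=n^{(3+\bw)/2}.
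\]
Logarithms are to base $2$. We ignore the rounding of polynomially large parameters.

\paragraph*{Rectangular matrix multiplication}
Let $\MM(a,b,c)$ be the time to multiply an $a\times b$ by a $b\times c$ matrix. The bounds below hold for every order of the three arguments. Each bilinear algorithm we use has a fixed finite set of rational constants. We run it modulo a large enough power of a fixed prime that divides none of the denominators, so integer results are exact and $O(\log n)$ bits suffice.

\begin{lemma}\label{lem:mm}
\begin{enumerate}
\item[(a)] $\MM(n,\sqrt n,n)\le n^{2+o(1)}$.
\item[(b)] If $s\le n$, then $\MM(n,n,s)\le n^{\bw+o(1)}(s/n)^{1/5}$ and $\MM(n,s,s)\le n^{\bw+o(1)}(s/n)^{6/5}$.
\item[(c)] If $n\le s\le n^2$, then $\MM(n,n,s)\le n^{\bw+o(1)}(s/n)^{15/16}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Uzna\'nski~\cite[Corollary 1.2]{Uzn26} proves, in characteristic zero, that $\MM(n,n^k,n)\le n^{1+k+1/(4k)+o(1)}$ for $k\ge1/2$. The case $k=1/2$ is (a). For (b), cut the matrices into $s\times s$ blocks. For (c), put $a=s/n$ and compose the algorithms for the shapes $a\times a\times a^2$ and $(n/a)\times(n/a)\times(n/a)$. This costs $a^{25/8}(n/a)^{\bw}n^{o(1)}$, and $25/8-11/5<15/16$.
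\end{proof}

\subsection{Na\"ive algorithm}

Keep the set $R$ of pairs reached so far, and go through the edges in order of time. At the edge $(j,k)$, \emph{test} every source $i$: if $(i,j)\in R$ and $(i,k)\notin R$, then add $(i,k)$ to $R$ and record the time. This takes $O(n^3)$ time.

Our algorithm gives each edge a \emph{list} of sources and tests only those. It is correct as long as every test that would succeed is performed.

\subsection{Classifying edges according to degrees}

We use a version of the partition in~\cite{DJW19}, with a threshold $\theta\le\Delta$ chosen later. Build a binary tree of time intervals. Its root is $[0,2^\ell)$ with $2n^2\le 2^\ell<4n^2$, and an interval is halved as long as it is longer than $\theta$. Write $I_v$ for the interval of node $v$, and put $s_v=|I_v|/\theta$.

The root receives all edges. Let $E_v$ be the set that $v$ receives. A vertex is \emph{low} at $v$ if it meets at most $\theta$ edges of $E_v$. We divide $E_v$ as follows.
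\begin{itemize}
\item The \emph{low edges} $L_v$ are those whose tail is low.
\item The \emph{high-low edges} $\Gamma_v$ are those whose head is low and whose tail is not.
\item Every other edge goes to the child whose interval contains its time.
\end{itemize}
We call each $L_v$ and each $\Gamma_v$ a \emph{group}, with interval $I_v$. At a leaf all vertices are low, so the groups partition the edges. Each time lies in the intervals of $O(\log n)$ groups, so the numbers $n_I$ sum to $\tilde O(n^2)$ over all groups.

The set $E_v$ meets at most $\min(n,4s_v)$ vertices. At the root this holds because $s_v\ge n$. Elsewhere, its endpoints were not low at the parent, which had at most $2|I_v|$ edges.

\subsection{Outline of our algorithm}

Each group fills the lists of its own edges. It deals with pairs reached before its interval when the interval begins, and with the other pairs as they are reached. This costs $\tilde O(n^2\theta)$ in total, plus calls to certain \emph{counters}.

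A counter can be built by one matrix product. With $\theta=\Delta$ this gives the old bound $n^{2+o(1)}\Delta$, and only the nodes with $s_v\approx n$ need that much time. We take $\theta$ polynomially smaller than $\Delta$ and build the counters for those nodes differently.

\section{Basic techniques}\label{sec:tech}

Throughout this section, $F$ is a group at a node $v$, its interval is $I$, and $R_I$ is the set of pairs reached before $I$.

\subsection{Blocks and counters}

For each vertex, sort its incoming edges in $F$ by time and cut them into \emph{buckets} of $\theta$ edges, the last possibly smaller. Build a balanced binary tree on these buckets, called the \emph{in-tree} of the vertex. Build its \emph{out-tree} from the outgoing edges in the same way, after discarding all but the latest edge of $F$ to each head. A node $b$ of one of these trees is a \emph{block}. Its set $V(b)$ consists of the other endpoints of the edges below it. The group has $O(s_v)$ blocks, and their sets have total size $O(|I|\log n)$.

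A \emph{counter} for a set $S$ of pairs takes a source $i$ and a block $b$ of $F$, and returns
\[
|\{k\in V(b):(i,k)\in S\}|.
\]
This is an entry of $SB_F$, where $B_F$ is the incidence matrix between vertices and blocks.

With a counter we can search the out-tree of $j$ for the heads $k$ with $(i,k)\notin S$. We descend into the blocks whose count is less than $|V(b)|$ and scan the buckets we arrive at. Apart from the first call, this takes $O(\log n)$ calls and $\tilde O(\theta)$ further time per head found.

\subsection{Entries of sparse products}

The next two data structures always answer exactly. The sequence of queries therefore does not depend on their random bits, even when each query depends on earlier answers, and the expected bounds apply to it.

\begin{lemma}\label{lem:regular}
There is $\gamma_0>0$ with the following property. Let $A,B$ be $n\times n$ $0/1$ matrices with at most $\Delta$ ones in every row and column. After preprocessing in expected time $O(n^{\bw-\gamma_0})$, any entry of $AB$ can be computed in expected time $O(\Delta n^{-\gamma_0})$.
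\end{lemma}
\begin{proof}
Since $\bw>11/5$, the exponent of $n/\Delta$ is strictly less than that of $(n\Delta)^{1/4}$. Choose $0<x\le1/20$ and $\beta<1/2$ with $n^{1+2x}/\Delta\le(n\Delta)^{\beta/2}$. Let $\delta\le x$ be given by Theorem~\ref{thm:thin} for $\beta$ and $\xi=x/2$. Put
\[
d=n^x,\qquad f=n^{\delta/4},\qquad N=\sqrt{n\Delta df}.
\]
Then $\sqrt n\le N\le n$ and $df\le n^{1/16}$. We prove the lemma with $n^{\gamma_0}=f$.

\emph{Large entries.} We find these through sampled witnesses, as in~\cite{CVX23}. Sample $3(ndf/\Delta)\ln n$ inner indices independently. For each sample $k_0$, compute and store the entries $(AB)_{ij}$ with $A_{ik_0}=B_{k_0j}=1$. An entry larger than $\Delta/(df)$ is missed with probability at most $n^{-3}$.

Each sample asks for the product of at most $\Delta$ rows with at most $\Delta$ columns, and each side has at most $\Delta^2$ ones. Split the inner indices as in~\cite{YZ05}. At most $\Delta^{11/8}$ of them have more than $\Delta^{5/8}$ ones in these rows, and fast multiplication handles them in time $\Delta^{3/8+9/4+o(1)}$. The others give at most $\Delta^{2+5/8}$ nonzero terms, which we enumerate. All samples together cost $ndf\Delta^{13/8+o(1)}=O(n\Delta^2/f)$.

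\emph{Filters.} Divide the inner indices at random into $\Delta/d$ classes. With high probability, each class has $O(nd/\Delta)\le N^\beta$ indices and each row of $A$ has $O(d)$ ones in each class. Repeat until this holds. Next choose independent random maps $\pi,\pi':[n]\to[N]$. Form $\tilde A$ by adding up the rows of $A$ with the same value of $\pi$, and form $\tilde B$ from the columns of $B$ using $\pi'$. For each class, apply Theorem~\ref{thm:thin} to the parts of $\tilde A$ and $\tilde B$ in that class. Since $N^\delta\ge f^2$, this costs $O((\Delta/d)N^{2-\delta})=O(n\Delta^2/f)$.

\emph{Queries.} If $(AB)_{ij}$ is stored, return it. Otherwise ask each class for its entry $(\pi(i),\pi'(j))$. This takes $O((\Delta/d)\sqrt d)=O(\Delta/f)$ time. If the answer is zero, the class contributes nothing to $(AB)_{ij}$. If it is positive, compute the contribution directly in $O(d)$ time.

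The number of positive answers is at most $(\tilde A\tilde B)_{\pi(i),\pi'(j)}$. Every row and column of $AB$ sums to at most $\Delta^2$, so the expectation of this entry is at most
\[
(AB)_{ij}+2\Delta^2/N+n\Delta^2/N^2=(AB)_{ij}+O(\Delta/(df)).
\]
Large entries are stored except with probability $n^{-3}$. Hence the direct computations take expected time $O(\Delta/f)$.
\end{proof}

\begin{lemma}\label{lem:sparse}
There is $\gamma\in(0,1/10)$ with the following property. Let $A,B$ be $n\times n$ $0/1$ matrices with at most $n^{1+\gamma}\Delta$ ones each. After preprocessing in expected time $O(n^{\bw-\gamma})$, any entry of $AB$ can be computed in expected time $O(\Delta n^{-\gamma})$.
\end{lemma}
\begin{proof}
Let $t=n^{\gamma_0/8}$ and $n^\gamma=t^{1/6}$. Only $O(n/t)$ rows and columns of $A$ and $B$ have more than $\Delta t^2$ ones. Compute their contribution to $AB$ by three products, each with one dimension $O(n/t)$. By Lemma~\ref{lem:mm}(b) this takes time $n^{\bw+o(1)}t^{-1/5}$.

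Distribute the remaining ones of each matrix at random among $2t^2$ matrices, repeating until none has more than $\Delta$ ones in a row or column. Apply Lemma~\ref{lem:regular} to the $O(t^4)$ pairs. Both of its bounds grow by a factor $O(n^{\gamma_0/2})$.
\end{proof}

\subsection{Pairs reached before the interval}

Let $\D_F$ be the set of pairs $(i,k)\notin R_I$ such that $(i,j)\in R_I$ for some edge $(j,k)\in F$. All of them are reached during $I$, so $|\D_F|\le n_I$.

\begin{lemma}\label{lem:first}
Given $\D_F$ and a counter for $R_I$, we can put $i$ on the list of the earliest such edge $(j,k)$, for every $(i,k)\in\D_F$. This takes $\tilde O(n_I)$ calls and $\tilde O(n_I\theta)$ further time.
\end{lemma}
\begin{proof}
Descend the in-tree of $k$ to the earliest bucket with a positive count, and scan it.
\end{proof}

If we hold the whole product $R_IB_F$, we can read $\D_F$ from it. Otherwise we need to search for $\D_F$ without finding the same pair too often. We do this by random sampling in the style of Clarkson~\cite{Cla95}.

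\begin{lemma}\label{lem:sample}
Let $X\subseteq R_I$. We can find all $(i,k)\notin R_I$ such that $(i,j)\in X$ for some $(j,k)\in F$, using $O(\log n)$ counters, each for a set $R_I\cup\D'$ with $\D'\subseteq\D_F$. In expectation this takes $\tilde O(|X|+n_I)$ calls and $\tilde O(|X|+n_I\theta)$ further time.
\end{lemma}
\begin{proof}
Let $X_0=X$, and let $X_{\ell+1}$ keep each element of $X_\ell$ independently with probability $1/2$. Start with $\D'=\emptyset$ and run rounds $\ell=\lceil\log n\rceil,\dots,0$. In round $\ell$, build a counter for $S=R_I\cup\D'$. For every $(i,j)\in X_\ell$, search the out-tree of $j$ for all heads $k$ with $(i,k)\notin S$. Add the pairs found to $\D'$ when the round ends. After round $0$, the set $\D'$ is the answer.

Fix $(i,k)\in\D_F$, and let $y$ be the number of in-neighbors $j$ of $k$ in $F$ with $(i,j)\in X_\ell$. In the first round, $(i,k)$ is found $y$ times, and $\mathbb E[y]\le1$. In a later round it is found only if none of these $y$ pairs lies in $X_{\ell+1}$. Given $X_\ell$, it is thus found $y2^{-y}\le1$ times in expectation. So the searches find $O(n_I\log n)$ heads in expectation.
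\end{proof}

\subsection{Pairs reached during the interval}

The treatment of high-low edges below follows the waiting lists of~\cite{DJW19}.

\begin{lemma}\label{lem:online}
Given a counter for $R_I$, we can ensure the following, with $\tilde O(n_I)$ calls and $\tilde O(n_I\theta)$ further time over the whole of $I$. As soon as a pair $(i,j)$ is reached at a time $t\in I$, the source $i$ is on the list of every edge $(j,k)\in F$ later than $t$ with $(i,k)\notin R_I$.
\end{lemma}
\begin{proof}
If $F=L_v$, then $j$ has at most $\theta$ outgoing edges in $F$. Put $i$ on the lists of those later than $t$.

Suppose $F=\Gamma_v$, so every head has at most $\theta$ incoming edges in $F$. We keep a set $S$ consisting of $R_I$ and some \emph{marked} pairs, initially none. To mark $(i,k)$, put $i$ on the lists of all future edges of $F$ into $k$. Also record in a dictionary an increment, for the source $i$, at each of the $O(\theta\log n)$ out-tree blocks that contain $k$. The given counter and the dictionary together form a counter for $S$ on the out-trees.

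When $(i,j)$ is reached at time $t$, we mark every $(i,k)\notin S$ for which the out-tree of $j$ has an edge to $k$ later than $t$. To find these pairs, scan the first bucket that has an edge later than $t$, cover the later buckets by $O(\log n)$ blocks, and search those blocks. The out-tree holds the latest edge from $j$ to each head. So every pair $(i,k)$ in the statement is marked now or was marked earlier.

A marked pair is reached during $I$ and is marked only once. Each reached pair and each mark costs $O(\log n)$ calls and $\tilde O(\theta)$ further time.
\end{proof}

\section{Main algorithm and analysis}\label{sec:main}

\subsection{Main algorithm}

With $\gamma$ from Lemma~\ref{lem:sparse}, set
\[
u=n^{\gamma/4},\qquad\theta=\Delta u^{-1/32}.
\]
A node $v$ and its groups are \emph{critical} if $n/u\le s_v\le nu$, and \emph{ordinary} otherwise. The intervals of the topmost critical nodes are called \emph{phases}. Each phase contains $O(u^2)$ critical groups, which have $O(nu\log n)$ blocks in total.

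\paragraph*{Ordinary groups}
When the interval $I$ of an ordinary group $F$ begins, we compute $R_IB_F$ in full, using only the vertices that $F$ meets. This table is a counter for $R_I$, and its entries at the roots of the in-trees give $\D_F$.

\paragraph*{Critical groups}
When a phase begins, let $R_0$ be the set of pairs reached so far. One matrix product gives $R_0B_F$ for all critical groups $F$ of the phase. We call it the \emph{phase table}.

Every counter that such a group needs is for a set $S=R_0+S'$, where all pairs of $S'$ are reached during the phase. Since $SB_F=R_0B_F+S'B_F$, it remains to supply entries of $S'B_F$. The matrix $B_F$ has $O(nu)$ columns and $O(nu\theta\log n)\le n^{1+\gamma}\Delta$ ones. If $|S'|\le n^{1+\gamma}\Delta$, we cut $B_F$ into $O(u)$ square matrices and apply Lemma~\ref{lem:sparse} to each. Otherwise we compute $S'B_F$ in full.

A pair of $\D_F$ arises from a pair in $R_0$ or from a pair in $X=R_I\setminus R_0$. We read those of the first kind from the phase table, and we find those of the second kind by Lemma~\ref{lem:sample}.

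\begin{algorithm}
\caption{Main algorithm}\label{alg:main}
\begin{algorithmic}[1]
\State Build the groups and their blocks. Set $R\gets\{(i,i)\}_i$ and all $OPT(i,k)\gets+\infty$.
\For{each time $t$ in increasing order}
  \If{a phase begins at $t$}
    \State Compute its phase table.
  \EndIf
  \For{each group $F$ whose interval begins at $t$}
    \State Build a counter for $R$, find $\D_F$, and apply Lemma~\ref{lem:first}.\label{line:old}
  \EndFor
  \For{each $i$ on the list of the edge $(j,k)$ with time $t$, if there is such an edge}
    \If{$(i,j)\in R$ and $(i,k)\notin R$}
      \State Add $(i,k)$ to $R$ and set $OPT(i,k)\gets t$.
      \State Apply Lemma~\ref{lem:online} to $(i,k)$ in every group whose interval contains $t$.\label{line:new}
    \EndIf
  \EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Correctness}

\begin{lemma}\label{lem:correct}
After each time $t$, the set $R$ in Algorithm~\ref{alg:main} equals that of the na\"ive algorithm.
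\end{lemma}
\begin{proof}
We use induction on $t$. Suppose the na\"ive algorithm adds $(i,k)$ at the edge $e=(j,k)$ with time $t$. Let $F$ be the group of $e$ and $I$ its interval. Then $(i,k)\notin R_I$.

If $(i,j)\in R_I$, then $(i,k)\in\D_F$. No earlier edge $(j',k)\in F$ has $(i,j')\in R_I$, since that edge would have reached $(i,k)$ before $t$. So Line~\ref{line:old} put $i$ on the list of $e$. Otherwise $(i,j)$ was reached during $I$ and before $t$, and after Line~\ref{line:new} for that pair, $i$ was on the list of $e$. Thus every successful test is performed. The tests are those of the na\"ive algorithm, so no other pair is added.
\end{proof}

\subsection{Running time}

There are $O(n^2/(s\theta))$ nodes with $s_v=s$. We will use the identity $(n/\theta)n^{\bw}=n^2\Delta u^{1/32}$.

\begin{lemma}\label{lem:t1}
Computing and reading the phase tables and the tables of the ordinary groups takes time $n^{2+o(1)}\Delta u^{-1/32}$.
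\end{lemma}
\begin{proof}
An ordinary group with $s_v=s$ needs a product of shape $n\times O(\min(n,s))\times O(s)$. A phase table costs $O(\log n)$ such products with $s=nu$. By Lemma~\ref{lem:mm}, the cost of one level of the tree is, up to a factor $n^{o(1)}$,
\[
(n/\theta)\,n^{\bw}(n/s)^{1/16}\quad\text{if }s\ge n,\qquad
(n/\theta)\,n^{\bw}(s/n)^{1/5}\quad\text{if }s\le n.
\]
On the levels in question, $s=\Omega(nu)$ or $s<n/u$. So each costs at most $n^{2+o(1)}\Delta u^{1/32-1/16}$. Reading a table costs no more than computing it.
\end{proof}

\begin{lemma}\label{lem:t2}
Building the counters of the critical groups takes expected time $n^{2+o(1)}\Delta/u$.
\end{lemma}
\begin{proof}
There are $O(nu/\theta)$ critical groups, and each builds $O(\log n)$ counters. A counter built by Lemma~\ref{lem:sparse} costs $O(un^{\bw-\gamma})$. The total for these is $\tilde O(n^2\Delta u^{2+1/32}n^{-\gamma})$.

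A product $S'B_F$ is computed in full only in a phase that reaches more than $n^{1+\gamma}\Delta$ pairs. There are at most $n^{1-\gamma}/\Delta$ such phases. Each needs $\tilde O(u^2)$ products of cost $un^{\bw+o(1)}$, for a total of $n^{2+o(1)}\Delta u^3n^{-\gamma}$. The lemma follows since $n^\gamma=u^4$.
\end{proof}

\begin{lemma}\label{lem:t3}
All remaining work takes expected time $\tilde O(n^2\Delta u^{-1/32})$.
\end{lemma}
\begin{proof}
Building the groups and blocks takes $\tilde O(n^2)$ time. The numbers $n_I$ sum to $\tilde O(n^2)$. The sizes $|X|$ sum to $O(n^2u^2)$, because a pair lies in $X$ only for critical groups of the phase in which it is reached. By Lemmas~\ref{lem:first}--\ref{lem:online}, there are $\tilde O(n^2u^2)$ calls to counters, each of expected cost $O(\Delta n^{-\gamma})$, and the further time is $\tilde O(n^2\theta)$. Each test is paid for by the insertion into the list.
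\end{proof}

Lemmas~\ref{lem:correct}--\ref{lem:t3} prove Theorem~\ref{thm:main} with $\varepsilon=\gamma/129$.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The reductions are standard~\cite{VWY09,Vas10}. The $(\min,\le)$-product $C_{ij}=\min_k\{B_{kj}:A_{ik}\le B_{kj}\}$ is APNP on a graph with three layers. The value $\min_k\max(A_{ik},B_{kj})$ is the smaller of two such entries, one for $A,B$ and one for $B^{\mathsf T},A^{\mathsf T}$. Reversing the order of the weights gives the $(\max,\min)$-product, and $O(\log n)$ squarings give APBP.
\end{proof}

\section{Entries of thin matrix products}\label{sec:thin}

We now prove Theorem~\ref{thm:thin}. We first show that a suitable matrix product is the sum of a part whose entries are cheap to compute one at a time and a part that has few independent entries. We then turn this into a data structure.

\subsection{Splits}

In this section a \emph{map} is a bilinear map $T:\Q^a\times\Q^b\to\Q^z$ whose values span $\Q^z$, with $z=z(T)\ge1$. We write $M\odot T$ for the direct sum of $M$ copies of $T$, and $T^\circ(x,y)=T(y,x)$. The map $\II_k$ is the inner product of length $k$, the map $\OO_k$ multiplies a scalar by a vector of length $k$, and $\langle a,b,c\rangle=\OO_a^\circ\otimes\II_b\otimes\OO_c$ is matrix multiplication.

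An \emph{$(r,\eta)$-split} of $T$ is a decomposition $T=L+H$ into bilinear maps such that every coordinate of $L$ is a bilinear form of rank at most $r$, and the values of $H$ span a space of dimension at most $\eta z(T)$. Let $\rho(T)$ be the infimum of all $r\ge0$ for which there are $C,\delta>0$ such that
\begin{center}
for every large $m$ and some $M\le2^{Cm}$, the map $M\odot T^{\otimes m}$ has a $(2^{rm},2^{-\delta m})$-split.
\end{center}
Taking $H=0$ shows that $\rho(T)$ is at most the logarithm of the largest rank of a coordinate of $T$. Sections~\ref{sec:linear}--\ref{sec:poly} prove the following.

\begin{theorem}\label{thm:rho}
$\rho(\langle4,2,4\rangle)=0$.
\end{theorem}

Write $S\rhd T$ if $z(S)=z(T)$ and there are matrices $A(t),B(t),C(t)$ over $\Q[t,t^{-1}]$ such that $C(t)S(A(t)x,B(t)y)$ is a polynomial in $t$ with constant term $T(x,y)$. This is the usual notion of degeneration, except that no output may be discarded. That condition makes $C(t)$ square, so we can use the following fact, proved in Appendix~\ref{app}.

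\begin{lemma}[\cite{Alm21,Kiv21}]\label{lem:rigid}
For all $z$ and $\xi>0$ there is $\delta>0$ such that the following holds for all large $m$. For every $z\times z$ matrix $C$, the power $C^{\otimes m}$ is the sum of a matrix with at most $2^{\xi m}$ nonzeros per row and a matrix of rank at most $2^{-\delta m}z^m$.
\end{lemma}

\begin{lemma}\label{lem:rho}
The following hold for all maps.
\begin{enumerate}
\item[(a)] $\rho(T\otimes U)\le\rho(T)+\rho(U)$, $\rho(T^{\otimes k})=k\rho(T)$, and $\rho(k\odot T)=\rho(T^\circ)=\rho(T)$.
\item[(b)] If $S\rhd T$, then $\rho(T)\le\rho(S)$. In particular, isomorphic maps have the same $\rho$.
\item[(c)] $\rho(U)\le\rho(T\otimes U)+\log z(T)$.
\item[(d)] Let $T=\bigoplus_hT_h$, $z_h=z(T_h)$, $z=z(T)$ and $T^*=\bigotimes_hT_h^{\otimes z_h}$. Then $\rho(T^*\otimes U)\le\rho(T^{\otimes z}\otimes U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) From an $(r,\eta)$-split $T=L+H$ and an $(r',\eta')$-split $U=L'+H'$ we get the $(rr',\eta+\eta')$-split $T\otimes U=L\otimes L'+(L\otimes H'+H\otimes U)$. This gives the first claim. It also gives the second, since an exponent can be rounded down to a multiple of $k$ by splitting off fewer than $k$ factors with $H=0$. The remaining claims follow from the definition.

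(b) By interpolation, $T^{\otimes m}$ is a linear combination of the $m$-th powers of $C(t)S(A(t)x,B(t)y)$ at $O(m)$ nonzero values of $t$. Take a split $L+H$ of $M\odot S^{\otimes m}$. Substituting into the inputs preserves its bounds. For each value of $t$, use Lemma~\ref{lem:rigid} on each of the $M$ copies to write the output transformation as $P+P'$, with $P$ sparse and $P'$ of low rank. Then
\[
(P+P')(L+H)=PL+\bigl(PH+P'(L+H)\bigr).
\]
Summing over the values of $t$ gives a split of $M\odot T^{\otimes m}$. Its rank bound has grown by a factor $O(m)2^{\xi m}$, and its second parameter is still exponentially small. Let $\xi\to0$.

(c) Let $z=z(T)$, and choose inputs $(x_s,y_s)$ whose $z$ values under $T$ form a basis. Restricting the $s$-th copy of $T$ to their multiples shows $T\otimes\II_z\rhd z\odot\II_1$. So $\rho(U)=\rho(z\odot U)\le\rho(T\otimes U)+\rho(\II_z)$, and $\rho(\II_z)\le\log z$.

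(d) Expand $(T^{\otimes z}\otimes U)^{\otimes m}$ as a direct sum. The summands with exactly $z_hm$ factors $T_h$ for every $h$ are copies of $(T^*\otimes U)^{\otimes m}$. They hold an $m^{-O(1)}$ fraction of the output coordinates, since theirs is the most likely type. Restrict a split to these summands.
\end{proof}

\subsection{An additive invariant}\label{sec:linear}

We replace $\rho$ by a function that is additive under $\otimes$. It plays the role of a point of Strassen's asymptotic spectrum~\cite{Str88}. Put $T_0=\langle4,2,4\rangle$.

\begin{lemma}\label{lem:psi}
There is a real function $\psi$ on maps with $\psi(T_0)=\rho(T_0)$ such that:
\begin{enumerate}
\item[(a)] $\psi(T\otimes U)=\psi(T)+\psi(U)$ and $\psi(k\odot T)=\psi(T^\circ)=\psi(T)$;
\item[(b)] $-\log z(T)\le\psi(T)\le\rho(T)$;
\item[(c)] $S\rhd T$ implies $\psi(S)\ge\psi(T)$;
\item[(d)] if $T=\bigoplus_hT_h$, then $\psi(T)\ge\sum_h\frac{z(T_h)}{z(T)}\psi(T_h)$.
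\end{enumerate}
\end{lemma}
\begin{proof}
Isomorphism classes of maps form a commutative semigroup under $\otimes$. Every commutative semigroup has an invariant mean~\cite{Day57}: a positive linear functional $\mathbb E$ on its bounded functions, with $\mathbb E[1]=1$, that is unchanged by translation. Fix a nonprincipal ultrafilter on the integers $J\ge1$, and define, with the limit taken along it,
\[
\psi(T)=\mathbb E_U\Bigl[\lim_J\frac1J\sum_{j<J}\bigl(\rho(T\otimes U\otimes T_0^{\otimes j})-\rho(U\otimes T_0^{\otimes j})\bigr)\Bigr].
\]
By Lemma~\ref{lem:rho}(a,c), each difference lies in $[-\log z(T),\rho(T)]$. So $\psi$ is well defined and satisfies (b). It is additive because $\mathbb E$ is invariant under $U\mapsto T\otimes U$. Invariance under $k\odot{}$ and parts (c) and (d) follow from Lemma~\ref{lem:rho}(a,b,d).

For $T=T_0$ the sum telescopes. Since $\rho(U\otimes T_0^{\otimes J})=J\rho(T_0)+O_U(1)$, the limit is $\rho(T_0)$ for every $U$. Finally, replace $\psi(T)$ by $(\psi(T)+\psi(T^\circ))/2$. This preserves all the properties, as $T_0^\circ$ is isomorphic to $T_0$.
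\end{proof}

Put $\tau=\psi(\II_2)$ and $\sigma=-\psi(\OO_2)$. Both are nonnegative by (b), and $\rho(T_0)=\tau-4\sigma$. So we must prove $\tau\le4\sigma$, and we may assume $\tau>0$. Define
\[
\Phi(T)=z(T)\bigl(\psi(T)+\sigma\log z(T)\bigr),\qquad\Psi(T)=2^{\psi(T)/\tau}.
\]
Then $\Phi(T\otimes\OO_2)=2\Phi(T)$ and $\Psi(T\otimes\II_2)=2\Psi(T)$.

\subsection{Maps that share a space}

The next lemma adapts the separation of a shared tensor leg from~\cite{OAI26}; see also the exposition~\cite{Li26}. That construction discards a constant fraction of the outputs. We choose the polynomial degrees so that only a vanishing fraction is left over, and we fill it with an independent product. Below, $\mathrm h(q)$ is the entropy of a distribution $q$.

\begin{lemma}\label{lem:share}
Let $T_0',\dots,T_{M-1}'$ be maps, with $M\ge2$.
\begin{enumerate}
\item[(a)] If they share the first input and $T(x,(y_h)_h)=(T'_h(x,y_h))_h$, then $\Phi(T)\ge\sum_h\Phi(T'_h)$.
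\item[(b)] If they share the output and $T((x_h)_h,(y_h)_h)=\sum_hT'_h(x_h,y_h)$, then $\Psi(T)\ge\sum_h\Psi(T'_h)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We first show that for every $K\ge1$,
\begin{equation}\label{eq:sepx}
(K+M-1)\odot(T\otimes\II_2)\ \rhd\ \bigoplus_h(T'_h\otimes\OO_K)\ \oplus\ (T\otimes\OO_{M-1}).
\end{equation}
Let $v$ range over $[0,K+M-1)$. Take fresh input vectors $x_g$, $y_{h,u}$, $x'$, $y'_{h,v}$, and form the polynomials
\[
x(\zeta)=\sum_{0\le g<M}x_g\zeta^g,\qquad y_h(\zeta)=\sum_{0\le u<K}y_{h,u}\zeta^u,\qquad y'_h(\zeta)=\sum_{v\notin[h,h+K)}y'_{h,v}\zeta^v.
\]
The left side of \eqref{eq:sepx} evaluates $T(x(\zeta),y(\zeta))+T(x',y'(\zeta))$ at $K+M-1$ points. Interpolation gives the outputs
\[
\sum_{g+u=v}T'_h(x_g,y_{h,u})+T'_h(x',y'_{h,v}),
\]
where the last term is absent for $v\in[h,h+K)$. Multiply $x_g$ by $t^{g^2}$, $y_{h,u}$ by $t^{h^2+2hu}$, $y'_{h,v}$ by $t^{2hv}$, and the output $(h,v)$ by $t^{-2hv}$. A term of the sum acquires the factor $t^{(g-h)^2}$, and the last term is unchanged. At $t=0$ the output is $T'_h(x_h,y_{h,v-h})$ for $v\in[h,h+K)$, and $T'_h(x',y'_{h,v})$ otherwise. This proves \eqref{eq:sepx}.

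Let $q_h=z(T'_h)/z(T)$. The power $T^{\otimes m}$ has the same form as $T$, with one piece for each word of length $m$. Keep as separate pieces the words in which each $h$ occurs $q_hm\pm m^{2/3}$ times, and merge all other words into one piece. There are now $M_m\le2^{(\mathrm h(q)+o(1))m}$ pieces, and the merged one holds an $o(1)$ fraction of the outputs.

Apply \eqref{eq:sepx} to these pieces, with $K$ a power of two in $[mM_m,2mM_m)$. The last summand holds at most a $1/m$ fraction of the outputs. It and the merged piece have $\psi\ge-O(m)$ by Lemma~\ref{lem:psi}(b). Also $\psi(\OO_K)=-\sigma\log K$. So Lemma~\ref{lem:psi} gives
\[
m\psi(T)+\tau\ge m\sum_hq_h\psi(T'_h)-m\sigma\,\mathrm h(q)-o(m).
\]
Dividing by $m$ and letting $m\to\infty$ gives (a).

(b) We first show that for every $K\ge2$,
\begin{equation}\label{eq:sepz}
(M+2K-2)\odot(T\otimes\II_2)\ \rhd\ \bigoplus_h(T'_h\otimes\II_K)\ \oplus\ (T\otimes\OO_{2K-2}).
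\end{equation}
Let $u,v$ range over $[0,K)$ and $g$ over $(-K,M+K-1)$. Put
\[
x_h(\zeta)=\sum_ux_{h,u}\zeta^u,\qquad y_h(\zeta)=\sum_vy_{h,v}\zeta^{h-v},\qquad y'(\zeta)=\sum_{g\notin[0,M)}y'_g\zeta^g.
\]
Evaluating $T(x(\zeta),y(\zeta))+T(x',y'(\zeta))$ at $M+2K-2$ nonzero points determines its coefficients
\[
\sum_{h+u-v=g}T'_h(x_{h,u},y_{h,v})+T(x',y'_g),
\]
where the last term is absent for $g\in[0,M)$. Multiply $x_{h,u}$ by $t^{-h^2-2hu}$, $y_{h,v}$ by $t^{2hv}$, $y'_g$ by $t^{-g^2}$, and the output $g$ by $t^{g^2}$. A term of the sum again acquires $t^{(g-h)^2}$. Only the terms with $h=g$ and $u=v$ remain at $t=0$, which proves \eqref{eq:sepz}.

Let $q$ be a rational distribution with all $q_h>0$, and let $m$ be a multiple of its denominators. In $T^{\otimes m}$, set to zero the inputs of all words except those in which each $h$ occurs exactly $q_hm$ times. This leaves $M_m=2^{(\mathrm h(q)-o(1))m}$ pieces, each spanning the output space. Apply \eqref{eq:sepz} with $K$ a power of two in $(M_m/(2m),M_m/m]$. The last summand holds at most a $2/m$ fraction of the outputs, so as before
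\[
\psi(T)\ge\sum_hq_h\psi(T'_h)+\tau\,\mathrm h(q).
\]
Letting $q_h$ tend to $\Psi(T'_h)/\sum_g\Psi(T'_g)$ gives (b).
\end{proof}

\subsection{Polynomial products}\label{sec:poly}

Consider the trilinear form $\mathsf K(a,b)=\sum_{0\le i<a,\,0\le j<b}x_iy_jz_{i+j}$. With the $z$-variables as outputs it is polynomial multiplication, which we denote $\PP(a,b)$; it has $a+b-1$ outputs. With the $y$-variables as outputs it is the map
\[
\WW(a,b):(x,z)\mapsto\Bigl(\sum_ix_iz_{i+j}\Bigr)_{j<b},
\]
which has $b$ outputs. With the $x$-variables as outputs it is $\WW(b,a)$. We use two degenerations from~\cite{OAI26}, the second with unequal lengths. They are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:poly}
Invertible substitutions over $\Q[t,t^{-1}]$ give the following degenerations. In each, the resulting pieces share the $x$-variables, have disjoint other variables, and are described up to isomorphism.
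\begin{enumerate}
\item[(a)] For $b\ge2$, two copies of $\mathsf K(a,b)$ that share the $x$-variables degenerate to $\mathsf K(a,b-1)$ and $\mathsf K(a,b+1)$.
\item[(b)] $\mathsf K(a,b'+b+c+a-1)$ degenerates to $\mathsf K(a,b')$, $\mathsf K(a,b)$, and a copy of $\mathsf K(a,c)$ with the roles of $y$ and $z$ exchanged.
\end{enumerate}
\end{lemma}

These are relations $\rhd$ for each of the three choices of output variables.

\begin{proof}[Proof of Theorem~\ref{thm:rho}]
Fix $a$, and put $f(b)=\Phi(\PP(a,b))$ and $g(b)=\Phi(\WW(a,b))$. Take $z$, and then $y$, as the outputs in Lemma~\ref{lem:poly}, and apply Lemma~\ref{lem:share}(a). We find that $f$ and $g$ are concave, and that with $\ell=b+c+a-1$,
\[
f(b'+\ell)\ge f(b')+f(b)+g(c),\qquad g(b'+\ell)\ge g(b')+f(b)+g(c)
\]
for all $b,b',c\ge1$. By concavity, every increment $f(b'+1)-f(b')$ and $g(b'+1)-g(b')$ is at least $(f(b)+g(c))/\ell$. Choose $b=a$ and $c=2a-1$, and define
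\[
F_a=\frac{\Phi(\PP(a,a))}{2a-1},\qquad G_a=\frac{\Phi(\WW(a,2a-1))}{2a-1},\qquad\mu_a=\frac{F_a+G_a}2.
\]
Then for all $b'\ge1$,
\begin{equation}\label{eq:slope}
\Phi(\PP(a,b'+1))-\Phi(\PP(a,b'))\ge\mu_a,\qquad\Phi(\WW(a,b'+1))-\Phi(\WW(a,b'))\ge\mu_a.
\end{equation}

Next fix $c$, and put $e(b)=\Psi(\WW(b,c))$. Take $x$ as the outputs of $\mathsf K(c,\cdot)$ in Lemma~\ref{lem:poly}, and apply Lemma~\ref{lem:share}(b) together with $\psi(T^\circ)=\psi(T)$. We find that $e$ is concave and that $e(b'+2b+c-1)\ge e(b')+2e(b)$. Hence $e(b+1)-e(b)\ge2e(b)/(2b+c-1)$. For $b=a$ and $c=2a-1$ this says
\begin{equation}\label{eq:grow}
\psi(\WW(a+1,2a-1))\ge\psi(\WW(a,2a-1))+\tau\log\frac{2a}{2a-1}.
\end{equation}

Pass from $\PP(a,a)$ to $\PP(a,a+1)=\PP(a+1,a)^\circ$ and then to $\PP(a+1,a+1)$, using \eqref{eq:slope} each time. Pass from $\WW(a,2a-1)$ to $\WW(a+1,2a-1)$ by \eqref{eq:grow}, and then to $\WW(a+1,2a+1)$ by using \eqref{eq:slope} twice. This gives
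\begin{align}
(2a+1)F_{a+1}&\ge(2a-1)F_a+\mu_a+\mu_{a+1},\label{eq:F}\\
(2a+1)G_{a+1}&\ge(2a-1)G_a+2\mu_{a+1}+(2a-1)\tau\log\frac{2a}{2a-1}.\nonumber
\end{align}
Adding the two inequalities yields
\[
(4a-1)(\mu_{a+1}-\mu_a)\ge(2a-1)\tau\log\frac{2a}{2a-1}.
\]
Hence $\mu_a\ge(\tau/4-o(1))\log a$. Summing \eqref{eq:F} then gives $F_a\ge(\tau/4-o(1))\log a$.

On the other hand, evaluation at $2a-1$ points shows that $\PP(a,a)$ is isomorphic to a map whose coordinates have rank one. So $\psi(\PP(a,a))\le\rho(\PP(a,a))=0$, and $F_a\le\sigma\log(2a-1)$. Letting $a\to\infty$ gives $\tau\le4\sigma$.
\end{proof}

\subsection{The data structure}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Choose $\kappa>0$ with $2\kappa<\xi$ and $1/(2+4\kappa)>\beta$. By Theorem~\ref{thm:rho} there are constants $C$ and $\delta_0\in(0,1)$ such that the following holds for every large power of two $b$. Put
\[
T=\langle b^2,b,b^2\rangle,\qquad z=b^4,\qquad r=\lfloor b^\kappa\rfloor,\qquad y=\lceil b^{4-\delta_0}\rceil,\qquad\eta=y/z.
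\]
Then $M\odot T$ has an $(r,\eta)$-split $L+H$ for some $M\le b^C$. Let $Q=Mz$. Since $\eta\log(Q/\eta)\to0$ as $b\to\infty$, we can fix $b$ so that $8\eta<1$ and $(Q/\eta)^{8\eta}\le b^{\kappa/2}$. From now on these numbers and the split are constants.

\emph{One step.} Call $M$ instances of a map a \emph{batch}. The $Mz$ coordinates of $L$ are inner products of length $r$. The coordinates of $H$ are linear combinations of $My$ bilinear forms, each an inner product of length $Q$. So for any map $U$, a batch of $T\otimes U$ reduces to $z$ \emph{private} batches of $\II_r\otimes U$ and $y$ \emph{shared} batches of $\II_Q\otimes U$. Each new input entry is a combination of at most $Q$ old ones. Each old output entry is a combination of one private output entry and at most $Q$ shared ones.

\emph{The recursion.} Let $N_0=\lceil b^{4\kappa k}\rceil$, and take the least $k$ with $N_0b^{2k}\ge N$. For large $N$ we have $b^k\ge N^\beta$. Padding changes $N$ by a constant factor, so we may assume that $N=N_0b^{2k}$ and that the product is an instance of $T^{\otimes k}\otimes\langle N_0,1,N_0\rangle$. Fill a batch with it and zero instances.

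Apply the step recursively, using up one factor $T$ at each depth. Let $J=\lceil8\eta k\rceil$. A branch stops as soon as it has taken $J$ shared steps, or else at depth $k$. The \emph{pattern} of a node records which of its steps were shared. The number of patterns at any one depth, and the number of patterns of all leaves, are at most
\[
p=\sum_{j\le J}\binom kj\le(ek/J)^J\le\eta^{-J}.
\]
Put $\Lambda=p\,r^kQ^J$. Our choice of $b$ gives $\Lambda=O(b^{3\kappa k/2})$, so $\Lambda\le\sqrt{N_0}$ for large $k$. A node at depth $\ell$ holds a batch of matrix products with both outer dimensions $N_0b^{2(k-\ell)}$ and inner dimension at most $r^kQ^Jb^{k-\ell}$.

\emph{Preprocessing.} Compute the inputs of all nodes. Depth $\ell$ has at most $pz^\ell$ nodes, and hence $O(\Lambda z^kN_0)$ input entries. Since $N^2=z^kN_0^2$, this takes time $O(kN^2/\sqrt{N_0})$.

Then compute and store all outputs of the leaves that took $J$ shared steps. Their inner dimension is at most the square root of their outer dimension. By Lemma~\ref{lem:mm}(a), they cost $N^{o(1)}$ per output entry. Each of their $\binom kJ$ patterns accounts for $M\eta^JN^2$ output entries, so the total number is at most
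\[
M(e\eta k/J)^JN^2\le M2^{-J}N^2.
\]
Both $J$ and $\log N_0$ are $\Omega(\log N)$. So preprocessing takes time $O(N^{2-\delta})$ for some $\delta>0$.

\emph{Queries.} Expand the requested entry down the recursion. For each pattern we arrive at no more than $Q^J$ output entries of leaves. Each of them is either stored or is an inner product of length at most $r^kQ^J$ of stored inputs. The time is $O(k\Lambda^2)=O(N^{2\kappa})=O(N^\xi)$.
\end{proof}

\appendix
\section{Two known facts}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
By Gaussian elimination, $C$ is a product of $O(z^2)$ matrices, each diagonal, a permutation, or of the form $I+cE_{ab}$ with $a\ne b$. When decompositions of the stated kind are multiplied, the row sparsities multiply and the ranks add. Powers of diagonal and permutation matrices have at most one nonzero per row. So it suffices to treat $I+cE_{ab}$.

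The entry $(v,w)$ of its $m$-th power is nonzero only if the word $w$ arises from the word $v$ by changing some letters $a$ into $b$. Put into the low-rank part all rows and columns whose number of letters $a$ differs from $m/z$ by more than $\nu m$. By Hoeffding's inequality, these are an exponentially small fraction. In the remaining nonzero entries, at most $2\nu m$ letters change. So each row has at most $\sum_{j\le2\nu m}\binom mj$ of them. Take $\nu$ small enough in terms of $z$ and $\xi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
(a) The two copies compute $(f,(p,q))\mapsto(fp,fq)$, where $f,p,q$ are polynomials in $\zeta$ with $\deg f<a$ and $\deg p,\deg q<b$. The pairs of the form $(\zeta p,-p)$ form a subspace of the second input and a subspace of the output. Multiplication by $f$ sends the former into the latter, and acts there as $\PP(a,b-1)$. The map $(p,q)\mapsto p+\zeta q$ has these subspaces as its kernels, and it identifies the action on the quotients with $\PP(a,b+1)$. So in suitable bases, multiplication by $f$ is block triangular with these two diagonal blocks. Rescaling the two subspaces by opposite powers of $t$ multiplies the off-diagonal block by $t$.

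(b) Cut the indices of $y$ into three consecutive intervals of lengths $b'$, $c+a-1$ and $b$. Cut the indices of $z$ into intervals of lengths $b'+a-1$, $c$ and $b+a-1$. A $y$-variable in the first or last interval occurs only with $z$-variables in the corresponding interval. Multiply the middle $y$-variables by $t$ and the middle $z$-variables by $t^{-1}$. At $t=0$, only terms in corresponding intervals remain. The outer intervals give $\mathsf K(a,b')$ and $\mathsf K(a,b)$. The middle ones give
\[
\sum_{0\le i<a,\ 0\le j<c}x_{a-1-i}\;y_{b'+i+j}\;z_{b'+a-1+j},
\]
which is $\mathsf K(a,c)$ with $y$ and $z$ exchanged.
\end{proof}

\end{document}
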